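\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[UKenglish]{babel}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{examp}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gt}{g_4^{\mathrm{top}}}
\newcommand{\gz}{g_{\Z}}
\newcommand{\hs}{\widehat{\sigma}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cores}{cor}

\begin{document}
\title{The topological four-genus from the signature function}
\author{Claude}
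\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the signature function determines the topological four-genus of every knot in $S^3$, up to an error which is linear in the number of generators of the Alexander module. For all but finitely many torus knots we show that there is no error. In particular, the topological four-genus of a large torus knot is asymptotically half of its smooth four-genus.
\end{abstract}
\maketitle

\section{Introduction}\label{section:1}

The \emph{topological four-genus} $\gt(K)$ of a knot $K\subset S^3$ is the least genus of an orientable, locally flat surface in $D^4$ bounded by $K$. Its smooth counterpart is subject to strong constraints from gauge theory. For instance, the smooth four-genus of the torus knot $T_{p,q}$ is $(p-1)(q-1)/2$ \cite{KM}, and Donald and Vafaee \cite{DV} applied Furuta's $10/8$ theorem \cite{Furuta} to spin fillings of $0$-surgery to show that a twisted torus knot with Alexander polynomial one is not smoothly slice. To say how much of this information is special to the smooth category one has to know $\gt$, and this has been an open problem even for torus knots.

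The classical lower bound comes from the Levine--Tristram signature $\sigma_K(\omega)$. Call $\omega\in S^1$ \emph{regular} if it is not a root of the Alexander polynomial $\Delta_K$, and let $\hs(K)$ be the maximum of $|\sigma_K(\omega)|$ over regular $\omega$. Then $\hs(K)\le 2\gt(K)$; see \cite{Powell} for the locally flat case. In this paper we prove a converse. Write $m(K)$ for the \emph{Nakanishi index}, the least number of generators of the Alexander module. Write $\gz(K)$ for the least genus of a surface as above whose complement has fundamental group $\Z$.

\begin{thm}\label{thm:main}
Every knot $K\subset S^3$ satisfies
\[
\tfrac12\hs(K)\;\le\;\gt(K)\;\le\;\gz(K)\;\le\;\tfrac12\hs(K)+7m(K)+23.
\]
\end{thm}

The error term is therefore at most $30$ for all torus knots, two-bridge knots and tunnel number one knots, whatever their genus. It can be removed when the signature function is large and mostly of one sign. Let $2h^+(K)$ and $2h^-(K)$ be the maxima of $\sigma_K(\omega)$ and of $-\sigma_K(\omega)$ over regular $\omega$, and let $\eta_K(\omega)$ be the nullity. We set $\sigma_K(1)=\eta_K(1)=0$, and positive knots have non-positive signatures.

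\begin{thm}\label{thm:exact}
Suppose that $h^-(K)-h^+(K)\ge 70m(K)+230$. Then
\[
\gz(K)=\tfrac12\max_{\omega\in S^1}\big(\eta_K(\omega)-\sigma_K(\omega)\big).
\]
If in addition the roots of $\Delta_K$ on $S^1$ are simple, then $\gt(K)=\gz(K)=\frac12\hs(K)$.
\end{thm}

The main application is the following locally flat counterpart of the Milnor conjecture.

\begin{thm}\label{thm:torus}
Let $p,q\ge2$ be coprime. Then
\[
\gt(T_{p,q})=\tfrac12\hs(T_{p,q})
\]
whenever $\hs(T_{p,q})\ge600$, and in particular whenever $(p-1)(q-1)\ge1200$. For the finitely many remaining torus knots the two sides differ by at most $30$. Consequently $\gt(T_{p,q})=pq/4+O(p+q)$, and the ratio of the topological to the smooth four-genus tends to $1/2$ as $p,q\to\infty$.
\end{thm}

Rudolph \cite{Rudolph} first observed that the two four-genera of a torus knot can differ. The limiting ratio was bounded above by $3/4$ by Baader, Feller, Lewark and Liechti \cite{BFLL}, by $2/3$ by McCoy \cite{McCoy}, and by $14/27$ by Baader, Banfield and Lewark \cite{BBL}. The last bound is the best that we know of. The paper \cite{BBL} also shows that the signature bound is sharp for $3$-strand torus knots, and suggests that it may be sharp for all torus knots. For general knots, the closest earlier upper bound is Feller's, in terms of the degree of $\Delta_K$ \cite{Feller}. There is an analogy with the theorem of Lee and Wilczy\'nski \cite{LW} on closed surfaces of minimal genus, where the relevant group is finite cyclic.

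We use two key tools. The first is a theorem of Feller and Lewark \cite{FL}, which rests on Freedman's work \cite{FQ} and reduces the problem to finding a small hermitian matrix presenting the Blanchfield pairing. The corresponding algebraic problem with real coefficients was solved by Borodzik and Friedl \cite{BF2}, and the rank of the associated Witt class over $\Q(t)$ was studied as a lower bound for the four-genus by Livingston \cite{Livingston}. The second tool is Suresh's theorem \cite{Suresh} on the Galois cohomology of function fields over number fields. It allows us to bound the part of that Witt class which signatures do not see.

Given $K$, we first write down a matrix of nearly optimal size whose signature function is close to that of $K$ and whose cokernel has two generators. The difference between this matrix and $K$ is represented, over $\Q(t)$, by a form whose rank is bounded in terms of $m(K)$. Adding this form gives a matrix in the correct Witt class. We then recover the Blanchfield pairing itself, at a cost proportional to the number of generators involved. For Theorem~\ref{thm:exact}, the excess is removed by writing positive polynomials as sums of squares.

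Besides torus knots, these bounds apply to torsion in the concordance group and to the twisted torus knots considered in \cite{DV}. We discuss both in Section~\ref{section:3}.

\section{The Genus Bound}\label{section:2}

In this section we deduce Theorem~\ref{thm:main} from three propositions about hermitian matrices, prove these in turn, and then prove Theorem~\ref{thm:exact}.

Let $\Lambda=\Z[t^{\pm1}]$ and $\Omega=\Q(t)$, with the involution $\bar t=t^{-1}$. The symmetric elements of $\Lambda$ are the integer polynomials in
\[
y=2-t-t^{-1}.
\]
As $t$ runs over $S^1$, the variable $y$ runs over $[0,4]$, and $y=0$ corresponds to $t=1$. We often regard signatures as functions of $y$. Hermitian forms are conjugate-linear in the first variable, and $A^*$ is the conjugate transpose of $A$. The ring $\Lambda$ is regular of dimension two, and its finitely generated projective modules are free \cite{Swan}.

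\begin{defn}
A hermitian $n\times n$ matrix $A$ over $\Lambda$ is \emph{admissible} if $\det A(1)=\pm1$. Its \emph{boundary} $\partial A$ is the nonsingular pairing $(u,v)\mapsto u^*A^{-1}v\in\Omega/\Lambda$ on $\coker A$. We say that $A$ \emph{presents} $K$ if $\partial A$ is isometric to the Blanchfield pairing of $K$. Two admissible matrices $A$ and $B$ are \emph{Witt equivalent} if $A\oplus-B$ has a totally isotropic subspace of half dimension over $\Omega$.
\end{defn}

If $L=\Lambda^n$ carries the form $A$, then $\partial A$ is the induced pairing on $L^\#/L$, where $L^\#\subset L\otimes\Omega$ is the dual lattice. Witt equivalent matrices have the same signature at all but finitely many $\omega\in S^1$. By continuity, they have the same signature at $\omega=1$.

\begin{thm}[{\cite[Theorem~1.1]{FL}}]\label{thm:FL}
A knot $K$ bounds a locally flat orientable surface of genus $g$ in $D^4$ whose complement has fundamental group $\Z$ if and only if $K$ is presented by a $2g\times2g$ matrix $A$ with $\sign A(1)=0$.
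\end{thm}

We choose the sign of the Blanchfield pairing so that every matrix $A$ presenting $K$ satisfies
\begin{equation}\label{eq:sig}
\sign A(\omega)-\sign A(1)=\sigma_K(\omega),\qquad \nul A(\omega)=\eta_K(\omega)
\end{equation}
for all $\omega\in S^1$; see \cite[Section~3]{BF1}. Since $\coker A$ has $m(K)$ generators, $\eta_K(\omega)\le m(K)$. Hence the one-sided limits of $\sigma_K$ at any point differ by at most $2m(K)$. There are no jumps at $\omega=\pm1$, because $\Delta_K(\pm1)$ is odd.

Here are the three propositions. Empty matrices are allowed.

\begin{prop}\label{prop:model}
Let $u\colon[0,4]\to\{0,\dots,h\}$ vanish near $0$ and be locally constant outside a finite set $Y\subset(0,4)$. For $a\in Y$, let $J_a\subset(0,4)$ be disjoint closed intervals with $a$ in the interior of $J_a$. There is an admissible $h\times h$ matrix $B$ such that $B(1)$ is positive definite, $\coker B$ is cyclic, and the number of negative eigenvalues of $B(\omega)$
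\begin{itemize}
\item equals $u(y)$ if $y$ lies in no $J_a$, and
\item lies between the one-sided limits of $u$ at $a$, inclusive, if $y\in J_a$.
\end{itemize}
\end{prop}

\begin{prop}\label{prop:rank}
Let $W$ be an admissible matrix of even size with $|\sign W(\omega)|\le2r$ for all but finitely many $\omega\in S^1$, where $r$ is an integer. Then $W$ is Witt equivalent to an admissible matrix of even size at most $4r+14$.
\end{prop}

\begin{prop}\label{prop:glue}
Let $A$ and $B$ be Witt equivalent admissible matrices. Suppose that $B$ has size $n$ and that $\coker A\oplus\coker B$ is generated by $k$ elements. Then there is an admissible matrix $D$ of size $n+2k$ with $\partial D\cong\partial A$ and $\sign D(1)=\sign B(1)$.
\end{prop}

Together they give the following statement, which is slightly stronger than Theorem~\ref{thm:main}.

\begin{thm}\label{thm:matrix}
For some integer $c$ with $0\le c\le7m(K)+23$, the knot $K$ is presented by a matrix $D$ such that $D(1)$ has $h^-(K)+c$ positive and $h^+(K)+c$ negative eigenvalues.
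\end{thm}

\begin{proof}
Write $m$ and $h^\pm$ for $m(K)$ and $h^\pm(K)$. By Theorem~\ref{thm:FL}, applied to a pushed-in Seifert surface, $K$ is presented by a matrix $A$ with $\sign A(1)=0$.

Let $Y$ consist of the values of $y$ at the roots of $\Delta_K$ on $S^1$, and fix intervals $J_a$. Apply Proposition~\ref{prop:model} to the functions $u^\pm$ given outside $Y$ by $\frac12\max(\pm\sigma_K,0)$. This yields matrices $B^\pm$ of sizes $h^\pm$. Put
\[
B=B^-\oplus-B^+,\qquad U=\langle1\rangle^{h^-}\oplus\langle-1\rangle^{h^+}.
\]
Then $\coker B$ has two generators and $\sign B(1)=\sign U$.

Where $B(\omega)$ is nonsingular, $\sign B(\omega)-\sign U$ is twice the number of negative eigenvalues of $B^+(\omega)$ minus twice the corresponding number for $B^-(\omega)$. Outside the intervals $J_a$, this is $\sigma_K(\omega)$. On $J_a$ it lies between the one-sided limits of $\sigma_K$ at $a$, since $u^+$ and $-u^-$ are both non-decreasing functions of $\sigma_K$. Therefore $W=A\oplus U\oplus-B$ has even size, $\sign W(1)=0$, and $|\sign W(\omega)|\le2m$ for all but finitely many $\omega$.

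By Proposition~\ref{prop:rank}, $W$ is Witt equivalent to an admissible matrix $B'$ of even size $\rho\le4m+14$, and $\sign B'(1)=0$. Thus $A\oplus U$, which presents $K$, is Witt equivalent to $B\oplus B'$. The sum of their cokernels has $k=m+2+\rho$ generators. Proposition~\ref{prop:glue} gives a matrix $D$ presenting $K$, of size $h^++h^-+\rho+2k$, with $\sign D(1)=h^--h^+$. The theorem holds with
\[
c=\tfrac12\rho+k=m+2+\tfrac32\rho\le7m+23.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the last inequality is new. Take the block sum of $D$ with $|h^--h^+|$ copies of $\langle1\rangle$ or of $\langle-1\rangle$, so that the signature at $t=1$ becomes zero. The result presents $K$ and has size $2\max(h^+,h^-)+2c=\hs(K)+2c$. Now apply Theorem~\ref{thm:FL}.
\end{proof}

\subsection{A matrix with prescribed signatures}

A diagonal matrix could have the signatures that we want, but its cokernel might need many generators. We use a tridiagonal matrix instead.

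\begin{proof}[Proof of Proposition~\ref{prop:model}]
For $y\in J_a$, let $u_0(y)\le u_1(y)$ be the one-sided limits of $u$ at $a$. For other $y$, put $u_0(y)=u_1(y)=u(y)$. Choose a rational number $a'$ in the interior of each $J_a$. For $1\le i\le h$, let $c_i\in\Z[y]$ be a positive multiple of $\prod(a'-y)$, where the product runs over those $a\in Y$ at which exactly one of the one-sided limits of $u$ is at least $i$. Then $c_i(y)>0$ if $i>u_1(y)$. Also $c_i<0$ on the closure of $\{y: i\le u_0(y)\}$, which is a compact subset of $(0,4]$.

Let $T$ be the $h\times h$ symmetric tridiagonal matrix with diagonal $(1,2,\dots,2)$ and with all entries next to the diagonal equal to $1$. Its leading principal minors equal $1$, so it is positive definite and unimodular. Its eigenvalues are at most $4$. Choose a positive integer $N$ such that $Nyc_i(y)<-4$ whenever $i\le u_0(y)$, and set
\[
B=T+Ny\,\diag(c_1,\dots,c_h).
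\]
Then $B(1)=T$. At each $y\in[0,4]$, the form is negative definite on the span of the first $u_0(y)$ basis vectors and positive definite on the span of the last $h-u_1(y)$. This gives the claim about eigenvalues. In $\coker B$, the $i$th column expresses the $(i+1)$st generator in terms of earlier ones, so $\coker B$ is cyclic.
\end{proof}

\subsection{Forms over $\Q(t)$}

Let $F=\Q(y)$ and $\delta=(t-t^{-1})^2=y(y-4)$, so that $\Omega=F(\sqrt\delta)$. For a field $E$ of characteristic zero, let $I^nE$ be the $n$th power of the fundamental ideal of the Witt ring of quadratic forms, and let $H^n(E)=H^n(E,\Z/2)$. We refer to \cite{EKM} for the following standard facts.
\begin{itemize}
\item Torsion in the Witt ring is $2$-primary, and a form is torsion if and only if its signature vanishes at every ordering (Pfister).
\item The intersection of the ideals $I^nE$ is zero (Arason--Pfister).
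\item There are isomorphisms $e_n\colon I^nE/I^{n+1}E\to H^n(E)$ taking Pfister forms to symbols \cite{OVV}. They satisfy $e_{n+1}(2q)=(-1)\cup e_n(q)$.
\item The Scharlau transfer for a quadratic extension preserves $I^n$, and corresponds under $e_n$ to corestriction (Arason).
\end{itemize}
The arithmetic input is the following case of Suresh's theorem.

\begin{thm}[\cite{Suresh}]\label{thm:suresh}
If $E$ is the function field of a curve over a totally imaginary number field, then every element of $H^3(E)$ is a symbol $(a_1)\cup(a_2)\cup(a_3)$.
\end{thm}

We descend to $F$ by the usual transfer argument.

\begin{lem}\label{lem:torsion}
Every torsion element of $I^3F$ is represented by a quadratic form of dimension $16$.
\end{lem}

\begin{proof}
Let $E=F(\sqrt{-1})$. There are exact sequences
\[
H^n(E)\xrightarrow{\ \cores\ }H^n(F)\xrightarrow{\ (-1)\cup\ }H^{n+1}(F).
\]
The field $E$ has transcendence degree one over $\Q(\sqrt{-1})$, so its cohomological dimension is at most $3$. Hence $(-1)\cup$ is injective on $H^n(F)$ for $n\ge4$. A nonzero $q\in I^4F$ lies in $I^nF\setminus I^{n+1}F$ for some $n\ge4$, and then $e_{n+j}(2^jq)\ne0$ for all $j$. Thus $I^4F$ is torsion-free.

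Now let $q\in I^3F$ be torsion. Then $2q=0$, so $(-1)\cup e_3(q)=0$, and $e_3(q)=\cores\xi$ for some $\xi\in H^3(E)$. By Theorem~\ref{thm:suresh}, $\xi=e_3(\pi)$ for a Pfister form $\pi$ of dimension $8$ over $E$. The transfer $q'$ of $\pi$ has dimension $16$, and it is torsion because $E$ has no orderings. So $q-q'$ is a torsion element of $I^4F$, and is zero.
\end{proof}

The next lemma realizes a signature function by Pfister forms, in the spirit of \cite{Mahe}. This is less efficient than Proposition~\ref{prop:model}, but it places the jumps exactly.

\begin{lem}\label{lem:field}
Let $V$ be a nonsingular hermitian space of even dimension over $\Omega$ whose signature has absolute value at most $2r$ at all but finitely many points of $S^1$. Then the anisotropic part of $V$ has dimension at most $4r+14$.
\end{lem}

\begin{proof}
Diagonalize $V$ as $\varphi=\langle f_1,\dots,f_n\rangle$ with $f_i\in\Q[y]$. We regard diagonal forms with entries in $F$ both as quadratic forms over $F$ and as hermitian forms over $\Omega$. Put $d=(-1)^{n/2}f_1\cdots f_n$ and $\varphi_1=\varphi\oplus\langle-1,d\rangle$. This has even dimension and trivial signed discriminant, so $\varphi_1\in I^2F$. Its signature $\tau(y)$ at a real number $y$ with $d(y)\ne0$ is therefore divisible by $4$. On $(0,4)$ we have $|\tau|\le2r+2$. If $l$ is the largest even integer with $l\le r+1$, then $\tau/2$ is even and $|\tau/2|\le l$ on $(0,4)$.

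Let $f\in\Q[y]$ be the product of the distinct irreducible factors of $d$. Its roots cut $(0,4)$ into intervals on which $\tau$ is constant and on which the sign of $f$ alternates. For each sign $\epsilon=\pm$, choose nonzero $g^\epsilon_1,\dots,g^\epsilon_l\in\Q[y]$ such that
\[
\sum_i\sgn g_i^\epsilon=\tau/2\quad\text{on every interval where }\epsilon f>0.
\]
This is possible because any two such intervals are separated by one with $\epsilon f<0$, and there we are free to give each $g^\epsilon_i$ a simple rational root. The form
\[
\psi=\big(\langle1,f\rangle\otimes\langle g_1^+,\dots,g_l^+\rangle\big)\oplus\big(\langle1,-f\rangle\otimes\langle g_1^-,\dots,g_l^-\rangle\big)
\]
lies in $I^2F$, has dimension $4l\le4r+4$, and has signature $\tau$ at all but finitely many points of $(0,4)$.

Let $\varphi_2=\varphi_1\oplus-\psi$ and $q=\langle1,-\delta\rangle\otimes\varphi_2\in I^3F$. Since $\delta>0$ outside $[0,4]$, the signature of $q$ vanishes at all but finitely many real numbers. The signs which an ordering of $F$ assigns to finitely many nonzero polynomials are also taken on some real interval. So $q$ has signature zero at every ordering, and is torsion. By Lemma~\ref{lem:torsion}, its anisotropic part has dimension at most $16$.

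Now $q$ is the quadratic form $v\mapsto\langle v,v\rangle$ of the hermitian space $\varphi_2$, viewed as a vector space over $F$. This construction doubles dimensions, and it preserves both anisotropic and hyperbolic forms. Hence the anisotropic part $\varphi_3$ of the hermitian space $\varphi_2$ has dimension at most $8$. Finally, $V$ has the same Witt class as $\langle1,-d\rangle\oplus\psi\oplus\varphi_3$, whose dimension is at most $2+(4r+4)+8$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Let $L$ be the lattice with form $W$, and let $I$ be a maximal totally isotropic subspace of $L\otimes\Omega$. By Lemma~\ref{lem:field}, the anisotropic space $V_0=I^\perp/I$ has even dimension at most $4r+14$. It remains to find an admissible lattice in $V_0$.

Let $L_0\subset V_0$ be the image of $L\cap I^\perp$, and let $L_1=\bigcap_{\mathfrak p}(L_0)_{\mathfrak p}$, where $\mathfrak p$ runs over the height one primes of $\Lambda$. This is the reflexive hull of $L_0$. As $\Lambda$ is regular of dimension two, $L_1$ is projective and hence free. The form on $L_1$ takes values in $\bigcap_{\mathfrak p}\Lambda_{\mathfrak p}=\Lambda$. Let $B'$ be its Gram matrix, which is Witt equivalent to $W$ over $\Omega$.

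Suppose that $\mathfrak p$ does not contain $\det W$. Then neither does $\bar{\mathfrak p}$. The semilocalization $O$ of $\Lambda$ at $\mathfrak p$ and $\bar{\mathfrak p}$ is a principal ideal domain with involution. The lattice $L_O$ is unimodular and $I\cap L_O$ is an isotropic direct summand, so
\[
L_1\otimes O=(I^\perp\cap L_O)/(I\cap L_O)
\]
is unimodular. Thus $\det B'\notin\mathfrak p$. It follows that every irreducible factor of $\det B'$ divides $\det W$, and so takes the value $\pm1$ at $t=1$. Hence $B'$ is admissible.
\end{proof}

\subsection{Recovering the Blanchfield pairing}

We begin with metabolic pairings, for which the size of a presentation is controlled by the number of generators alone.

\begin{lem}\label{lem:metabolic}
Let $(M,b)$ be the boundary of an admissible matrix, and suppose that $M$ is generated by $k$ elements. If $M$ has a submodule $P$ with $P=P^\perp$, then $(M,b)\cong\partial D_0$ for an admissible $2k\times2k$ matrix $D_0$ with $\sign D_0(1)=0$.
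\end{lem}

\begin{proof}
The values of $b$ lie in $\Delta^{-1}\Lambda/\Lambda$ for some $\Delta$ with $\Delta(1)=\pm1$. This group has no $\Z$-torsion. Since $P=P^\perp$, it follows that $Q=M/P$ has no $\Z$-torsion. Every maximal ideal of $\Lambda$ contains a prime number, so $Q$ has positive depth at each maximal ideal in its support. By the Auslander--Buchsbaum formula, $Q$ has projective dimension at most one.

Let $x_1,\dots,x_k$ generate $M$. The kernel of the resulting map $\Lambda^k\to Q$ is then free of rank $k$. Let the columns of a $k\times k$ matrix $R$ be a basis for it. Then $\sum_iR_{ia}x_i\in P$ for each $a$. Also $\det R(1)=\pm1$, since $Q=(t-1)Q$.

The module $\operatorname{Hom}(Q,\Omega/\Lambda)$ is generated by the rows of $R^{-1}$, and $b$ identifies it conjugate-linearly with $P^\perp=P$. So there are generators $z_1,\dots,z_k$ of $P$ with $b(z_i,x_j)\equiv(R^{-1})_{ij}$. Choose a hermitian matrix $G$ over $\Omega$ with $G_{ij}\equiv b(x_i,x_j)$. This is possible on the diagonal because every antisymmetric element of $\Lambda$ has the form $w-\bar w$ with $w\in\Lambda$. The matrix
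\[
H=\begin{pmatrix}G&(R^{-1})^*\\R^{-1}&0\end{pmatrix}
\]
lifts the values of $b$ on the generators $x_1,\dots,x_k,z_1,\dots,z_k$ of $M$. Its inverse is
\[
D_0=\begin{pmatrix}0&R\\R^*&-R^*GR\end{pmatrix}.
\]
Modulo $\Lambda$, the entries of $R^*GR$ are values of $b$ on $P\times P$. They therefore lie in $\Lambda$. So $D_0$ is admissible, and its zero block shows that $\sign D_0(1)=0$.

Since $b$ is nonsingular, the kernel of the surjection $\Lambda^{2k}\to M$ consists of those $v$ with $Hv\in\Lambda^{2k}$. This is $D_0\Lambda^{2k}$, and so $(M,b)\cong\partial D_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Let $L$ be the lattice with form $A\oplus-B$, let $M=L^\#/L$, and let $I\subset L\otimes\Omega$ satisfy $I=I^\perp$. Let $P$ consist of the elements of $M$ having a nonzero integer multiple in the image of $I\cap L^\#$. The values of the pairing on $M$ lie in a group without $\Z$-torsion, so $P\subset P^\perp$.

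For the reverse inclusion, let $x\in L^\#$ represent an element of $P^\perp$. We use a subscript $\Q$ for extension of scalars to the principal ideal domain $\Q[t^{\pm1}]$. The functional $\langle x,\cdot\rangle$ takes values in $\Q[t^{\pm1}]$ on $I\cap L^\#_\Q$, which is a direct summand of $L^\#_\Q$. Hence it agrees there with $\langle v,\cdot\rangle$ for some $v\in L_\Q$. Then $x-v\in I^\perp=I$, and so $x$ represents an element of $P$.

By Lemma~\ref{lem:metabolic}, $\partial A\oplus-\partial B\cong\partial D_0$, where $D_0$ has size $2k$ and $\sign D_0(1)=0$. Let $N$ be the lattice with form $D_0\oplus B$, so that
\[
N^\#/N\cong\partial A\oplus-\partial B\oplus\partial B.
\]
The diagonal $\Gamma=\{(0,z,z)\}$ is isotropic, and $\Gamma^\perp=\coker A\oplus\Gamma$. Let $N'\subset N^\#$ be the preimage of $\Gamma$. The form on $N'$ takes values in $\Lambda$, and $(N')^\#/N'=\Gamma^\perp/\Gamma\cong\partial A$. The module $N^\#/N'\cong\coker A\oplus\coker B$ has projective dimension at most one. So $N'$ is projective, and hence free of rank $n+2k$. Let $D$ be its Gram matrix.

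Multiplication by $t-1$ is onto on $N'/N\cong\coker B$. Hence $N/(t-1)N\to N'/(t-1)N'$ is a surjection between free abelian groups of the same rank, and so is an isomorphism. Therefore $D(1)$ is congruent over $\Z$ to $D_0(1)\oplus B(1)$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:matrix} and~\ref{thm:main}.

\subsection{Removing the error term}

When $h^-$ is much larger than $h^+$, the matrix in the proof of Theorem~\ref{thm:main} has many summands $\langle-1\rangle$. We use these to split off the superfluous positive directions. We need Pourchet's theorem \cite{Pourchet}: a polynomial in one variable over $\Q$ which is non-negative on $\R$ is a sum of five squares of such polynomials with rational coefficients.

\begin{lem}\label{lem:norms}
If $P\in\Q[t^{\pm1}]$ is symmetric and positive on $S^1$, then $P=\sum_{i=1}^5\bar f_if_i$ for some $f_i\in\Q[t^{\pm1}]$.
\end{lem}

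\begin{proof}
Regard $P$ as a polynomial in $z=(t+t^{-1})/2$. It is positive on an interval $[-1-\epsilon,1+\epsilon]$ with $\epsilon>0$. For large $j$, the polynomial $S=P-(1-z^2)z^{2j}$ is positive on $\R$. Indeed, $(1-z^2)z^{2j}$ tends uniformly to zero on $[-1,1]$, is negative elsewhere, and exceeds $|P|$ in absolute value on $|z|\ge1+\epsilon$ once $j$ is large. Write $S=a_1^2+\dots+a_5^2$ with $a_i\in\Q[z]$. Take $f_1=a_1+z^j(t-t^{-1})/2$ and $f_i=a_i$ for $i>1$. Then $\bar f_1f_1=a_1^2+(1-z^2)z^{2j}$, as required.
\end{proof}

\begin{lem}\label{lem:split}
Let $D$ be a hermitian matrix over $\Lambda$ such that $D(\omega)$ has a positive eigenvalue for every $\omega\in S^1$. Then $D\oplus\langle-1\rangle^9$ is congruent over $\Lambda$ to $\langle1\rangle\oplus D'$ for some hermitian matrix $D'$.
\end{lem}

\begin{proof}
Let $n$ be the size of $D$, and put $U_\theta=\{v\in\C^n: v^*D(e^{i\theta})v>0\}$. This set deformation retracts to the complement of the origin in a nonzero complex vector space, so it is path connected. It contains real vectors when $\theta=0$ or $\pi$.

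Subdivide $[0,\pi]$ into at least two closed intervals such that, on each, a single vector lies in every $U_\theta$. We may take the first and last of these vectors to be real. At a point $\theta_0$ of the subdivision, join the two adjacent vectors by a path in $U_{\theta_0}$. By compactness this path lies in $U_\theta$ for all $\theta$ near $\theta_0$, so we can traverse it over a short interval around $\theta_0$. We obtain a continuous function $v(\theta)\in U_\theta$ on $[0,\pi]$ with real values at the endpoints. Extend it to the circle by $v(-\theta)=\overline{v(\theta)}$. The extension has real Fourier coefficients, and so by Fej\'er's theorem it is a uniform limit of elements of $\Q[t^{\pm1}]^n$.

Hence there is $v\in\Q[t^{\pm1}]^n$ with $v^*Dv>0$ on $S^1$. After scaling, $v^*Dv>1$ on $S^1$. Lemma~\ref{lem:norms} gives $v^*Dv-1=\sum_{i=1}^5\bar f_if_i$. Choose a positive integer $N$ which clears the denominators of $v$ and of the $f_i$, and write $N^2-1=n_1^2+\dots+n_4^2$ with $n_i\in\Z$. The vector
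\[
(Nv,\,Nf_1,\dots,Nf_5,\,n_1,\dots,n_4)
\]
has square $1$ in $D\oplus\langle-1\rangle^9$. It spans an orthogonal summand, whose complement is projective and hence free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $s=\max_\omega(\eta_K(\omega)-\sigma_K(\omega))$, so that $s\ge2h^-$. Suppose that a $2g\times2g$ matrix presents $K$ and has signature zero at $t=1$. By \eqref{eq:sig}, it has exactly
\[
g-\tfrac12\big(\eta_K(\omega)-\sigma_K(\omega)\big)
\]
positive eigenvalues at $\omega$. So $s$ is even, and Theorem~\ref{thm:FL} gives $\gz(K)\ge s/2$. Moreover, if $g>s/2$, the matrix has a positive eigenvalue at every $\omega$.

Take $D$ and $c$ from Theorem~\ref{thm:matrix} and put $n=h^--h^+$. By hypothesis $n\ge10c$. The matrix $D\oplus\langle-1\rangle^n$ presents $K$, has signature zero at $t=1$, and has size $2g_0$, where $g_0=h^-+c\le s/2+c$.

Suppose inductively that $D_j\oplus\langle-1\rangle^{n-10j}$ presents $K$, has signature zero at $t=1$, and has size $2(g_0-j)$. If $g_0-j>s/2$, then $j<c$ and so $n-10j\ge10$. Also $D_j(\omega)$ has a positive eigenvalue for every $\omega$. Lemma~\ref{lem:split} gives a congruence
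\[
D_j\oplus\langle-1\rangle^{n-10j}\cong\langle1\rangle\oplus\langle-1\rangle\oplus D_{j+1}\oplus\langle-1\rangle^{n-10(j+1)}.
\]
Deleting the first two summands completes the inductive step. The process stops at a matrix of size $s$, and so $\gz(K)=s/2$.

Finally, at a simple root of $\Delta_K$ on $S^1$ the nullity is one and exactly one eigenvalue changes sign. The value of $\eta_K-\sigma_K$ there is the larger of the two one-sided limits of $-\sigma_K$. If all roots on $S^1$ are simple, then $s=2h^-=\hs(K)$, and the conclusion follows from $\frac12\hs(K)\le\gt(K)\le\gz(K)$.
\end{proof}

\section{Examples}\label{section:3}

To apply these theorems we need a bound on $m(K)$. Suppose that the knot group has $n+1$ generators. After Nielsen moves we may assume that one of them abelianizes to $t$ and the others to $1$, and then the latter generate the Alexander module. So $m(K)$ is at most the tunnel number of $K$, and is less than its bridge number and its braid index.

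\subsection{Torus knots}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $K=T_{p,q}$ and $g=(p-1)(q-1)/2$. The knot group has two generators, so $m(K)=1$. The roots of $\Delta_K$ are simple. For $0<\theta\le1$, let $C(\theta)$ be the number of pairs of positive integers $(i,j)$ with $i/p+j/q<\theta$. Then $C(1)=g$. The standard formula for the signatures of torus knots \cite{Litherland} can be written, at regular points, as
\begin{equation}\label{eq:torus}
-\tfrac12\sigma_K(e^{2\pi i\theta})=g-C(\theta)-C(1-\theta).
\end{equation}

Translate the pairs counted by $C(1-\theta)$ by $(\lfloor\theta p\rfloor,0)$. The resulting pairs are counted by $C(1)$ but not by $C(\theta)$. So \eqref{eq:torus} is non-negative, $h^+(K)=0$, and $h^-(K)=\frac12\hs(K)$. Theorem~\ref{thm:exact} now gives $\gt(K)=\frac12\hs(K)$ if $h^-(K)\ge300$. Theorem~\ref{thm:main} bounds the difference by $30$ in all cases.

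Each pair $(i,j)$ counted by $C(1/2)$ gives four pairs $(2i-\epsilon,2j-\epsilon')$, with $\epsilon,\epsilon'\in\{0,1\}$, which are counted by $C(1)$. These are all distinct, so $C(1/2)\le g/4$. By \eqref{eq:torus}, $\hs(K)\ge g$. Thus $(p-1)(q-1)\ge1200$ implies $\hs(K)\ge600$.

Finally, $C(\theta)=\frac12pq\theta^2+O(p+q)$ uniformly in $\theta$. So \eqref{eq:torus} equals $pq\,\theta(1-\theta)+O(p+q)$, and its maximum is $pq/4+O(p+q)$. The smooth four-genus is $g$ by \cite{KM}.
\end{proof}

\begin{examp}
For $n\ge34$,
\[
\gt(T_{n,n+1})=\left\lfloor\frac{(n+1)^2}{4}\right\rfloor-1.
\]
\end{examp}

To see this, write $\theta=x/(n(n+1))$ and consider \eqref{eq:torus} as a function of $x$. It starts at zero and rises by $n-1$ on the interval $0<x<n$. For $1\le k\le n-1$, it falls by one at each of $x=nk+1,\dots,nk+k-1$ and then rises by one at each of $x=nk+k+1,\dots,nk+n-1$. For $x>n^2$ it only falls. Its maximum is therefore
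\[
\max_{0\le l\le n-1}\Big(n-1+\sum_{k=1}^l(n-2k)\Big)=n-1+\left\lfloor\frac{(n-1)^2}{4}\right\rfloor=\left\lfloor\frac{(n+1)^2}{4}\right\rfloor-1.
\]
This is at least $300$ when $n\ge34$.

\subsection{Torsion and algebraically slice knots}

Freedman's theorem says that a knot with $m(K)=0$ is topologically slice. The following extends this to knots whose signatures vanish.

\begin{cor}\label{cor:torsion}
If $K$ has finite order in the smooth, topological or algebraic concordance group, then $\gt(K)\le7m(K)+23$. If $K$ is algebraically slice, then $\gt(K)\le\gz(K)\le m(K)$.
\end{cor}

\begin{proof}
A knot of finite order has $\hs(K)=0$, so the first claim follows from Theorem~\ref{thm:main}. The Blanchfield pairing of an algebraically slice knot has a submodule $P=P^\perp$ \cite{Kearton}, so the second follows from Lemma~\ref{lem:metabolic} and Theorem~\ref{thm:FL}.
\end{proof}

For instance, every algebraically slice two-bridge knot bounds a locally flat surface of genus at most one in $D^4$. The dependence on $m(K)$ cannot be dropped: there are algebraically slice knots \cite{Gilmer} and knots of order two \cite{Miller} with arbitrarily large topological four-genus. Corollary~\ref{cor:torsion} shows that any such examples must have large Nakanishi index, whichever obstruction is used to detect them.

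For $\gz$, both terms in Theorem~\ref{thm:main} are needed, up to a constant factor. Theorem~\ref{thm:FL} gives $m(K)\le2\gz(K)$, and $\gz(K)=0$ when $m(K)=0$. So every knot satisfies
\[
\tfrac12\max\big(\hs(K),m(K)\big)\le\gz(K)\le\tfrac12\hs(K)+30m(K).
\]

\subsection{Twisted torus knots}

The obstruction of \cite{DV} is best suited to generalized twisted torus knots, which are obtained from torus knots by inserting full twists in groups of adjacent strands. If such a knot $K$ is the closure of a braid on $n$ strands, then $m(K)\le n-1$, and so
\[
0\le\gt(K)-\tfrac12\hs(K)\le7n+16.
\]
This holds regardless of the number, positions and signs of the twists, and indeed for every knot of braid index at most $n$. Thus, with the number of strands fixed, a smooth lower bound which exceeds the signature bound by more than $7n+16$ necessarily detects a difference between the smooth and topological categories.

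We have not tried to optimize the constants, and our argument does not decide whether $\gt=\frac12\hs$ for the finitely many torus knots with $\hs<600$. The positive results of \cite{BBL} cover some of these, and it would be interesting to settle the rest. It would also be interesting to know whether the hypothesis of Theorem~\ref{thm:exact} can be weakened to a lower bound on $\hs(K)$ in terms of $m(K)$, with $|\sigma_K|$ in place of $-\sigma_K$ in the conclusion. Our proof needs a large unimodular definite summand, which is not available when $h^+$ and $h^-$ are close.

\end{document}
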